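# The equivariant Tamagawa invariant $T\Omega^{loc}(L/K,1)$ for all Galois extensions of number fields

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

To a Galois extension $L/K$ of number fields Burns attached an invariant $T\Omega^{loc}(L/K,1)$, lying in a relative $K$-group of the integral group-ring, and he conjectured that it vanishes (see Conjecture 3.2). We use the published formulation of Bley and Burns [3]. Snaith [30] verified the conjecture for those quaternion extensions of $\mathbf Q$ whose decomposition group at 2 is a proper subgroup. Here we prove it for every Galois extension of number fields, together with Breuning's refinement [6] for local fields (Theorem 6.2). Chinburg's $\Omega(2)$-conjecture [11] follows in full.

The conjecture was previously known for tame extensions [3], for abelian extensions of $\mathbf Q$ ([3], [8]) and for extensions of $\mathbf Q$ of degree at most 15 [5]. The last result includes the quaternion fields left open in [30]. Further wildly ramified families are treated in [4], [6] and [17].

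In §2 we recall the Hom-description and construct determinantal functions from Laurent series. In §3 the local invariant is written as a regulator divided by a Gauss sum. In §4 we show that, under cyclotomic twisting, this quotient is given by an invertible power series. In §5 we evaluate the series at highly ramified twists and obtain congruences for its constant term. These congruences prove the conjecture in §6.

Several ideas come from earlier work.

- Twisting by very ramified characters is Deligne's method [14]. Nickel [25] proposed attacking the local conjecture by localising an Iwasawa algebra at $p$.
- The shift of weights in §4 follows the work of Nakamura [23] and Ishida–Nakamura [16] over $\mathbf Q_p$. Proposition 4.7 is close in spirit to the Lubin–Tate $\varepsilon$-isomorphisms of [21].
- The proof of Theorem 4.8 imitates the Bernstein–Siciak theorem on separately analytic functions.
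- The elements $b_N$ of §5 are Riemann sums for Colmez's direct image [13] under the logarithm. Related constructions appear in [24] and [28].

## 2 Relative K-groups and determinantal functions

**2.1** *The Hom-description*

Fix a prime $p$, which may be 2. Let $C$ be the completion of $\overline{\mathbf Q}_p$, with integers $\mathcal O_C$ and valuation $v$. Let $W=W(\overline{\mathbf F}_p)\subset\mathcal O_C$, and let $\mathcal O^t$ be the integers of the maximal tame extension $\mathbf Q_p^t$. Absolute Galois groups are written $\Omega_K$.

Let $G$ be a finite group. Its representations are realised over the integers $\mathcal O\subset \mathcal O_C$ of some finite extension of $W[1/p]$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O$. If $x$ is a square matrix over a group-ring of $G$, then $Det(x)(V)$ denotes its determinant in the representation $V$. We call a function of $V$ *determinantal* if it lies in the group $Det(GL(W[G]))$. This group is stable under the substitution $V\mapsto V^\vee$.

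For $R=\mathbf Z_p$ or $\mathcal O^t$ there is an isomorphism
$$K_0(R[G],\overline{\mathbf Q}_p)\cong Hom(R(G),\overline{\mathbf Q}_p^{\,*})/Det(GL(R[G])).$$
By Taylor's fixed point theorem, $K_0(\mathbf Z_p[G],\mathbf Q_p)$ injects into $K_0(\mathcal O^t[G],\overline{\mathbf Q}_p)$ (see [6] and [4] §2.1).

**Lemma 2.2**

*There is an integer $m\ge1$, depending only on $|G|$, with the following property. Let $f$ represent the image of $x\in K_0(\mathbf Z_p[G],\mathbf Q_p)$ in $K_0(\mathcal O^t[G],\overline{\mathbf Q}_p)$. If $f$ is congruent modulo $p^m$ to a determinantal function on all irreducible representations, then $x=0$.*

**Proof**

Suppose that $f\equiv Det(w)$. By approximation we may take the coefficients of $w$ in $W\cap\mathcal O^t$. Then $h=f/Det(w)$ is $\Omega_{\mathbf Q_p^t}$-equivariant and congruent to 1. Let $e_V$ be the primitive central idempotents. For large $m$ the element $\sum_V h(V)^{1/\dim V}e_V$, defined by the binomial series, lies in $1+p\mathcal O^t[G]$. Its determinant is $h$, so the image of $x$ vanishes. □

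**2.3** *Leading coefficients*

Write $R\{\{X\}\}$ for the $p$-adic completion of $R[[X]][1/X]$ and $R\langle X^{-1}\rangle$ for that of $R[X^{-1}]$. Each unit of $\mathcal O\{\{X\}\}$ is uniquely a product
$$w=w_-X^jw_+,\qquad w_-\in1+X^{-1}\mathfrak m\langle X^{-1}\rangle,\quad w_+\in\mathcal O[[X]]^*.$$
Hence $lc(w)=w_+(0)$ defines a homomorphism to $\mathcal O^*$. If $w\equiv1$ modulo $p^m$, then so are $w_\pm$. Consequently, if $w$ is congruent modulo $p^m$ to a power series whose constant term $a_0$ is a unit, then $lc(w)\equiv a_0$ modulo $p^m$.

Let $\breve{\mathbf A}$ be the $p$-adic completion of the maximal unramified extension of $W\{\{X\}\}$. Its Galois group is $\mathcal H=\Omega_{\overline{\mathbf F}_p((X))}$.

**Proposition 2.4**

(i) *If $x\in GL_r(W\{\{X\}\}[G])$, then $V\mapsto lc(Det(x)(V))$ is determinantal.*

(ii) *Let $s\mapsto\bar s$ be a continuous homomorphism from $\mathcal H$ to $[G,G]$. Suppose that $b\in\breve{\mathbf A}[G]^*$ satisfies $\bar s\cdot s(b)=b$ for all $s\in\mathcal H$. Then $Det(b)(V)\in\mathcal O\{\{X\}\}^*$, and $V\mapsto lc(Det(b)(V))$ is determinantal.*

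**Proof**

(i) Let $J$ be the radical of $W[G]$, so that $W[G]/J$ is a product of matrix algebras over $\overline{\mathbf F}_p$. Apply the theory of elementary divisors modulo $J$ and lift. This gives $x=x_1\Delta x_2x_3$, where $x_1,x_2\in GL_r(W[[X]][G])$ and $x_3\equiv1$ modulo $J$. Here $\Delta=\sum X^{j_i}e_i$ for orthogonal idempotents $e_i\in M_r(W[G])$ with sum 1.

Successive approximation modulo the powers of $J$ gives $x_3=x_-x_+$, where $x_--1$ has entries in $X^{-1}J\langle X^{-1}\rangle$ and $x_+-1$ has entries in $J[[X]]$. The determinants of $\Delta$ and $x_-$ have leading coefficient 1. So our function is $Det((x_1x_2x_+)(0))$.

(ii) The first assertion holds because $\det_V$ is trivial on $[G,G]$. Two choices of $b$ differ by a unit of $W\{\{X\}\}[G]$. By (i) it therefore suffices to find one $b$ with $lc(Det(b)(V))=1$ for all $V$.

Let $I$ be the image of $\mathcal H$ and $P$ its normal Sylow $p$-subgroup. Put $e=[I:P]$ and $Y=X^{1/e}$. By the Katz–Gabber theorem ([19] Theorem 1.4.1), our $I$-extension of $\overline{\mathbf F}_p((X))$ comes from an étale $I$-cover of $\mathbf G_m$ which is tame at $\infty$. This gives an étale $P$-cover of the affine $Y^{-1}$-line. It lifts to an étale $P$-extension $R'$ of $W\langle Y^{-1}\rangle$, with an action of $I$ and an equivariant embedding in $\breve{\mathbf A}$.

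Choose a point $\infty'$ above $Y^{-1}=0$. Its stabiliser $I_0$ is a complement to $P$ in $I$. The trace from $R'$ is surjective, so there is an $a\in R'$ of $P$-trace 1 which equals 1 at $\infty'$ and 0 on the rest of that fibre. After averaging we may suppose that $a$ is fixed by $I_0$. Put
$$b_1=\sum_{s\in P}s(a)\,s,\qquad b_2=\sum_{j=0}^{e-1}Y^je_j,$$
where $e_j\in W[I_0]$ is the idempotent of the character $s\mapsto(s(Y)/Y)^{-j}$.

The element $b_1$ is a unit of $R'[P]$, since it has augmentation 1. We have $s\cdot s(b_1)=b_1$ for $s\in P$. For $s\in I_0$ we have $s\cdot s(b_1)=b_1s$ and $s\cdot s(b_2)=b_2$. Hence $b=b_1b_2$ satisfies the hypothesis.

Now $Det(b_1)(V)$ is $I$-invariant, so it is a unit of $\mathcal O\langle X^{-1}\rangle$, and its value at $\infty$ is 1. Also $Det(b_2)(V)$ is an invariant power of $Y$, hence a power of $X$. Both have leading coefficient 1. □

## 3 The invariants $T\Omega^{loc}(L/K,1)$ and $R_{L/K}$

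**3.1** For a Galois extension $L/K$ of $p$-adic fields with group $G$, Breuning [6] defines
$$R_{L/K}=T_{L/K}+C_{L/K}+U_{L/K}-M_{L/K}\in K_0(\mathbf Z_p[G],\mathbf Q_p).$$
The term $U_{L/K}$ vanishes in $K_0(\mathcal O^t[G],\overline{\mathbf Q}_p)$ ([6] Proposition 2.12). The other terms are recalled in the proof of Lemma 3.5. We shall use the following facts.

(a) For number fields, $T\Omega^{loc}(L/K,1)$ lies in $K_0(\mathbf Z[G],\mathbf Q)=\oplus_pK_0(\mathbf Z_p[G],\mathbf Q_p)$. Its $p$-component is $\sum_{v|p}Ind_{G_w}^G R_{L_w/K_v}$ ([3] Corollary 6.3, [6] Theorem 4.1).

(b) $R_{L/K}$ is compatible with restriction to subgroups and passage to quotients ([6] §3).

(c) $R_{L/K}$ has finite order, and it vanishes when $L/K$ is tame ([6] §3).

**Conjecture 3.2**

(i) ([3]) $T\Omega^{loc}(L/K,1)=0$ for every Galois extension of number fields.

(ii) ([6]) $R_{L/K}=0$ for every Galois extension of $p$-adic fields.

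**3.3** *Gauss sums*

Until §6, $K$ denotes a finite extension of $\mathbf Q_p$, with uniformiser $\pi$ and different $\mathfrak D$. We regard characters of $\Omega_K$ as characters of $K^*$, with uniformisers corresponding to geometric Frobenius elements. The cyclotomic character is then $\varepsilon(s)=N_{K/\mathbf Q_p}(s)\,|N_{K/\mathbf Q_p}(s)|_p$. Let $\mathbf e$ be the standard character of $\mathbf Q_p/\mathbf Z_p$, with values in $\overline{\mathbf Q}_p$, and put $\zeta_n=\mathbf e(p^{-n})$.

Write $g(V)$ for the local Galois Gauss sum of the *dual* of $V$. If $\xi$ is a character of conductor $\pi^n$, with $n\ge1$, and $c$ generates $\pi^n\mathfrak D$, then
$$g(\xi)=\sum_{s\in(\mathcal O_K/\pi^n)^*}\xi(s/c)\,\mathbf e(Tr(s/c)).$$
The function $g$ is multiplicative and equals 1 on unramified characters of $\Omega_{\mathbf Q_p}$. It satisfies $g(Ind\,\xi)=g(\xi)g(Ind\,1)$.

For $a\in\mathbf Z_p^*$ define a character of $\mathbf Q_p^*$ by $\chi_{a,n}(s)=\zeta_n^{a\log s}$, where $\log p=0$. Let $V$ be a representation of $\Omega_{\mathbf Q_p}$ with finite image. By [14] Lemme 4.16, for all large $n$ and all $a$,
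$$g(V\otimes\chi_{a,n})=g(\chi_{a,n})^{\dim V}{\det}_V(-a/p^n).\tag{1}$$

**Definition 3.4** *The regulator*

Let $L/\mathbf Q_p$ be Galois with group $G$, and let $\Gamma$ be the group of the cyclotomic $\mathbf Z_p$-extension of $\mathbf Q_p$. Put $\mathbf p=p$ if $p$ is odd and $\mathbf p=4$ if $p=2$. Write $\Lambda=\mathbf Z_p[[\Gamma]]=\mathbf Z_p[[T]]$, where $1+T$ is the image of $\exp(\mathbf p)\in\mathbf Z_p^*$. Characters $\chi$ of $\Gamma$ are the points of the open $T$-disc.

Let $\Omega_{\mathbf Q_p}$ act on $\Lambda[G]$ by left multiplication through $\Gamma\times G$. Then $R\Gamma(\mathbf Q_p,\Lambda[G](1))$ is a perfect complex of right $\Lambda[G]$-modules, whose formation commutes with base change ([15] §1.6). By the Euler characteristic formula and Swan's theorem it is represented by a complex
$$P^*:\quad\Lambda[G]^{r_0}\xrightarrow{d_0}\Lambda[G]^{r_0+1+r_2}\xrightarrow{d_1}\Lambda[G]^{r_2}$$
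in degrees $0,1,2$. For $\chi$ of finite order, $P^*\otimes_{\Lambda[G]}(V\otimes\chi)$ computes $H^*(\mathbf Q_p,V\otimes\chi(1))$.

Suppose that $V\otimes\chi$ has no trivial constituent. Then only $H^1$ is non-zero. Kummer theory and the logarithm identify it with $(\overline{\mathbf Q}_p\otimes_{\mathbf Q_p}V\otimes\chi)^{\Omega_{\mathbf Q_p}}$. Multiplying out the scalars gives an isomorphism $\log:H^1\otimes C\to V_C$.

Choose a left inverse $s$ of $d_0$, and a linear map $l$ which agrees with $\log$ on cocycles. Define
$$Reg(V,\chi)=\det\big((s,l,d_1):V_C^{r_0+1+r_2}\longrightarrow V_C^{r_0}\oplus V_C\oplus V_C^{r_2}\big).$$
This is independent of $s$ and $l$, and it is multiplicative in $V$. Up to a sign independent of $\chi$, it is the value of $\det(\log)$ on the basis of $\det H^1$ determined by the bases of $P^*$.

**Lemma 3.5**

*The image of $-R_{L/\mathbf Q_p}$ in $K_0(\mathcal O^t[G],\overline{\mathbf Q}_p)$ is represented by $V\mapsto f(V^\vee)$, for a unit-valued function $f$ which is given on non-trivial irreducible representations by*
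$$f(V)=\frac{Reg(V,1)}{g(V)}\quad(V\text{ ramified}),\qquad f(\nu)=\frac{1-\nu(p)/p}{1-\nu(p)^{-1}}\,Reg(\nu,1)\quad(\nu\text{ unramified}).$$

**Proof**

We read off the definitions in [6] §2 (see also [4] §2.1 and [25] §1). The dual appears because those sources use left modules. The term $T_{L/\mathbf Q_p}$ is represented by the Galois Gauss sums.

The term $C_{L/\mathbf Q_p}$ is the refined Euler characteristic of $R\Gamma(L,\mathbf Z_p(1))[1]\oplus\mathbf Z_p[G][-1]$. The trivialisation is made from the valuation, the logarithm and the resolvent map $a\mapsto\sum_{s\in G}s(a)s^{-1}$. The valuation affects only the trivial representation. On the others, the isomorphism from the odd terms to the even terms is $(s,l,d_1)^{-1}$.

Let $Fr$ be the arithmetic Frobenius. Away from the trivial representation, $M_{L/\mathbf Q_p}$ is represented by $(1-p^{-1}Fr)/(1-Fr^{-1})$ on unramified characters and by 1 on ramified irreducibles. These descriptions give the formulae. The values of $f$ are units by §3.1(c). □

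We shall not need to know $f(1)$.

## 4 The local terms in families of characters

By a *unit* on a rigid space we mean a nowhere vanishing analytic function. A unit on an open polydisc has constant absolute value. If $U$ is a polydisc and $u$ is the coordinate on $\mathbf G_m$, then a unit on $\mathbf G_m\times U$ is a power of $u$ times a unit on $U$.

**Lemma 4.1**

*Let $\mathbf D$ be a product of open unit discs over $C$, each carrying a Lubin–Tate group law (for example, the multiplicative law). A bounded analytic function $\Phi$ has the same supremum on the torsion points as on $\mathbf D$.*

**Proof**

By treating the variables one at a time we reduce to a single disc. Let $\pi$ and $q$ be the uniformiser and the residue cardinality belonging to its group law. The set $Z_n$ of points of exact order $\pi^n$ has $z_n=(q-1)q^{n-1}$ elements, each of valuation $\rho_n=v(\pi)/z_n$.

Let $\Phi\ne0$ have $N_n$ zeros of valuation $\rho_n$. Since $\Phi$ is bounded, its Newton polygon shows that $\sum N_n/z_n<\infty$. Hence $\liminf nN_n/z_n=0$. Let $v_\rho$ denote the Gauss valuation on the circle $v=\rho$. For $y\in Z_n$,
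$$v(\Phi(y))=v_{\rho_n}(\Phi)+\sum_{t}\big(v(y-t)-\rho_n\big),$$
where $t$ runs through those $N_n$ zeros.

For each $t$ discard a point $y_t\in Z_n$ nearest to $t$. Then
$$\sum_{y\ne y_t}v(y-t)\le\sum_{y\neq y_t}v(y-y_t)\le n\,v(\pi).$$
So some remaining $y$ satisfies $v(\Phi(y))\le v_{\rho_n}(\Phi)+nN_nv(\pi)/(z_n-N_n)$. The result follows on letting $n\to\infty$ along a suitable subsequence. □

**4.2** *The determinant of cohomology*

Let $d=[K:\mathbf Q_p]$, let $E\subset C$ be a large finite extension of $\mathbf Q_p$, and let $\Sigma$ be the ordered set of embeddings of $K$ in $E$. Extend each $\tau\in\Sigma$ to an element $\tilde\tau\in\Omega_{\mathbf Q_p}$.

The rigid space of characters of $K^*$ is $\mathcal X=\mathbf G_m\times\mathcal T$. Here $u\in\mathbf G_m$ gives the unramified character $\mu_u$ with $\mu_u(\pi)=u$, and $\mathcal T=\{x\mid x(\pi)=1\}$ is a finite union of $d$-dimensional open polydiscs. The weights of $\delta\in\mathcal X$ are defined by $\delta(s)=\prod_\tau\tau(s)^{w_\tau(\delta)}$ for $s$ near 1. Each $\sigma\in\Sigma$ is itself a point of $\mathcal X$, and $\sigma_0=\sigma\mu_{\sigma(\pi)}^{-1}\in\mathcal T$ is the corresponding Lubin–Tate character.

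We use the following results of [20] §§4.4, 6.2 and [26].

There is a family of rank one cyclotomic $(\varphi,\Gamma_K)$-modules over the Robba ring, $\mathcal R(x\mu_u)=D_{rig}(x)\otimes\mathcal R(\mu_u)$, which is compatible with tensor products. Its cohomology $H^*(\delta)$ is that of a perfect complex on $\mathcal X$, whose formation commutes with base change. For families of Galois characters this is Galois cohomology.

Away from the characters $\prod\tau^{-k_\tau}$ and $\varepsilon\prod\tau^{k_\tau}$, with all $k_\tau\ge0$, only $H^1$ is non-zero, and it is locally free of rank $d$. The inverse determinant of the complex is therefore a line bundle $\mathcal L$ on $\mathcal X$ which extends $\wedge^dH^1$.

**Lemma 4.3**

*The bundle $\mathcal L$ has a nowhere vanishing section $z$.*

**Proof**

On the slice $\varepsilon\mathcal T=\{u=u_0\}$ the complex comes from a perfect complex over the semilocal ring $\mathbf Z_p[[\mathcal O_K^*]]$. So we may fix a trivialisation there.

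Let $U\subset\mathcal T$ be a closed polydisc, and let closed annuli $A_r$ exhaust $\mathbf G_m$. Line bundles on $A_r\times U$ are trivial [27]. Choose trivialisations $z_r$ which extend the given one. After multiplying them by powers of $u/u_0$, we may assume that the constant term dominates in the Laurent expansion in $u$ of each $z_{r+1}/z_r$. Then $z_{r+1}/z_r\to1$ uniformly on every fixed $A_s\times U$.

Hence the $z_r$ converge to a trivialisation on $\mathbf G_m\times U$. Such an extension is unique up to a power of $u/u_0$, so the extensions can be chosen compatibly as $U$ grows. □

**4.4** *Shifting a weight*

By [20] §6.2 there is a factorisation $t=\prod_\tau t_\tau$, up to a unit, with $t_\tau\mathcal R\cong\mathcal R(\tau)$. Fixing these isomorphisms gives commuting inclusions $j_\tau:\mathcal R(\delta\tau)\to\mathcal R(\delta)$.

Consider a family over an affinoid algebra $A$. The cokernel $\mathcal R(\delta)/t_\tau$ is the limit over $n_0$ of the product of the Sen modules of levels $n\geq n_0$, and $\varphi$ raises the level by one. Thus $\varphi-1$ is surjective on it, with kernel $D_{Sen,\tau}(\delta)$. Its cohomology is therefore $H^*(\Gamma_K,D_{Sen,\tau}(\delta))$. The Sen module has rank one over $K(\zeta_\infty)\otimes_{K,\tau}A$, with Sen operator $w_\tau(\delta)$. This has two consequences.

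(a) If $w_\tau$ is not a zero-divisor, the cohomology of the cokernel is an invertible $A/w_\tau$-module in degree 1.

(b) If $w_\tau=0$, then $N_\tau(\delta)=D_{Sen,\tau}(\delta)^{\Gamma_K}$ is an invertible $A$-module, compatible with tensor products. The cohomology is $N_\tau(\delta)$ in degree 0 and $N_\tau(\delta)\log\varepsilon$ in degree 1. So there is an exact sequence
$$H^0(\delta)\to N_\tau(\delta)\xrightarrow{\exp_\tau}H^1(\delta\tau)\xrightarrow{j_\tau}H^1(\delta)\xrightarrow{\exp_\tau^*}N_\tau(\delta)\to H^2(\delta\tau).\tag{2}$$

For de Rham characters, $N_\tau(\delta)$ is the $\tau$-component of $D_{dR}(\delta)$, and the inclusions $j_\rho$ induce isomorphisms on $D_{dR}$. Up to sign, $\exp_\tau$ and $\exp^*_\tau$ are then the $\tau$-components of the Bloch–Kato exponential and dual exponential. These maps are functorial for $(\varphi,\Gamma)$-modules ([22] §2).

For a family of Galois characters with $w_\tau=0$, Sen theory ([2] §4.1) gives $N_\tau(\delta)=(C\hat\otimes_{K,\tau}A(\delta))^{\Omega_K}$. Moreover $c\otimes a\mapsto\tilde\tau(c)a$ trivialises this module over $A\hat\otimes_EC$. Let $\mathbf a_\tau(\delta)$ be the resulting basis, which is analytic and multiplicative in $\delta$. Let $\mathbf t_\tau\in N_\tau(\varepsilon\tau^{-1})$ correspond to the standard basis of $D_{dR}(\mathbf Q_p(1))$, and put
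$$\mathbf h_\tau(\delta)=\exp_\tau(\mathbf a_\tau(\delta)\otimes\mathbf t_\tau)\in H^1(\delta\varepsilon)\hat\otimes C.$$
If $\xi\neq1$ has finite order, then the $\mathbf h_\tau(\xi)$ are, up to a fixed sign, the basis dual to the functionals $\tilde\tau\circ\log$.

**Definition 4.5**

From now on $\eta$ denotes a non-trivial point of finite order in $\mathcal T$, and $\pi^{n(\eta)}$ is its conductor. For characters $\delta=\eta\mu_u\prod_{\rho\ne\tau}\rho^{k_\rho}$ we define a basis $\mathbf n_\tau(\delta)$ of $N_\tau(\delta)\otimes C$ as a tensor product of the following bases.

- For $\eta$ we take $\mathbf a_\tau(\eta)$.
- For $\mu_u$ we take the basis given by the standard generator of $\mathcal R(\mu_u)$. It is analytic and multiplicative in $u\in\mathbf G_m$.
- For $\rho\neq\tau$ we take the element which $j_\rho$ sends to 1.

Fix $\sigma\in\Sigma$ and let $\delta=\eta\varepsilon\mu_u\sigma^{-k}$, with $k\ge0$. Since $\eta\neq 1$, all the groups $H^0$ and $H^2$ which occur below vanish. We define a basis $\omega(\delta)$ of $\wedge^dH^1(\delta)\otimes C$.

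- If $k=0$, put $\omega(\delta)=\bigwedge_\tau\exp_\tau(\mathbf n_\tau(\delta\tau^{-1}))$. This is a basis, because $\oplus\exp_\tau$ is the connecting map for $\mathcal R(\delta)\subset t^{-1}\mathcal R(\delta)$ and so is injective.
- If $k=1$, use the same formula, but replace the $\sigma$-th factor by a class $h$ with $\exp_\sigma^*(h)=\mathbf n_\sigma(\delta)$. This is a basis by (2).
- If $k\ge2$, put $\omega(\delta)=j_\sigma\,\omega(\delta\sigma)$. This is a basis by §4.4(a).

Define $r(\delta)\in C^*$ by $z(\delta)=r(\delta)\omega(\delta)$. As a function of $u$ it is a unit on $\mathbf G_m$. Hence there is an integer $a(\eta,k)$ such that
$$r(\eta\varepsilon\mu_u\sigma^{-k})=u^{a(\eta,k)}\,r(\eta\varepsilon\sigma^{-k}).\tag{3}$$
The integer $a(\eta)=a(\eta,0)$ does not depend on $\sigma$.

**Lemma 4.6**

*There is a unit $c_\sigma$ on $\mathcal X$ such that, for $\delta=\eta\varepsilon\mu_u\sigma^{-k}$,*
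$$r(\delta\sigma)=\begin{cases}(1-k)\,c_\sigma(\delta)\,r(\delta)&\text{if }k\ge2,\\ \pm\, c_\sigma(\delta)\,r(\delta)&\text{if }k=1.\end{cases}$$
*In particular, for fixed $k$, the difference $a(\eta,k)-a(\eta)$ depends only on the component of $\mathcal T$ containing $\eta$.*

**Proof**

Taking determinants in §4.4(a) gives $j_\sigma z(\delta\sigma)=w_\sigma(\delta)c_\sigma(\delta)z(\delta)$ for a unit $c_\sigma$ on $\mathcal X$. Since $w_\sigma(\delta)=1-k$, this settles the case $k\ge2$.

For $k=1$, deform $\delta$ to $\delta_s=\delta\exp(s\log\varepsilon)$, with $s$ small, so that $w_\sigma(\delta_s)=s$. This merely twists the action of $\Gamma_K$. The cohomology of $\mathcal R(\delta_s)/t_\sigma$ is therefore computed by $N_\sigma(\delta)\otimes[A\to A]$, with differential $s+O(s^2)$.

Extend $h$ to a class $h_s\in H^1(\delta_s)$. Then $sh_s=j_\sigma(h'_s)$ for some class $h_s'$, and the definition of the connecting map gives $h_0'=\pm\exp_\sigma(\mathbf n_\sigma(\delta))$. The map $j_\sigma$ carries the remaining factors of $\omega(\delta\sigma)$ to those of $\omega(\delta)$. Hence, at $s=0$, the map $s^{-1}\wedge^dj_\sigma$ sends $\omega(\delta\sigma)$ to $\pm\omega(\delta)$, as required.

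The last assertion holds because, on each component of $\mathcal X$, the unit $c_\sigma$ is a fixed power of $u$ times a function on $\mathcal T$. □

Now extend scalars to $C$. Let $\mathcal T_\sigma\subset\mathcal T$ be the smooth curve on which $w_\tau=0$ for all $\tau\ne\sigma$. It contains $\sigma_0$ and all points of finite order.

**Proposition 4.7**

(i) *There is a unit $F_\sigma$ on $\mathcal T_\sigma$ with $F_\sigma(\eta)=r(\eta\varepsilon)/g(\eta)$ for all $\eta$.*

(ii) *The function $F_\sigma(x\sigma_0)/F_\sigma(x)$ extends to a unit on $\mathcal T$.*

(iii) *The integer $a(\eta)+n(\eta)$ depends only on the component of $\mathcal T$ containing $\eta$.*

**Proof**

*Step 1: Fourier theory.* Let $\mathbf D_\sigma$ be the open disc with the $\sigma$-conjugate of a Lubin–Tate law for $\pi$, and let $\partial$ be its invariant derivation. By [29] §§2–3, the points $y\in\mathbf D_\sigma$ parametrise the locally $\sigma$-analytic characters $\kappa_y$ of $\mathcal O_K$. Torsion points correspond to characters of finite order. Every analytic function on $\mathbf D_\sigma$ has the form $y\mapsto\int\kappa_y\,dm$ for a locally $\sigma$-analytic distribution $m$. The operator $\partial$ corresponds to multiplication by $\varpi\sigma(s)$, for a constant $\varpi\neq0$.

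Choose $c$ with $\pi^c\log\mathcal O_K^*\subset\mathcal O_K$. Define a homomorphism $i_\sigma:\mathbf D_\sigma\to\mathcal T$ by $i_\sigma(y)(s)=\kappa_y(\pi^c\log s)$ for $s\in\mathcal O_K^*$. Let $\mathcal T^0$ be the identity component of $\mathcal T$. Characters of an open subgroup of $\mathcal O_K$ extend to $\mathcal O_K$. So $i_\sigma$ has image $\mathcal T_\sigma\cap\mathcal T^0$, and it maps the torsion points onto those of $\mathcal T^0$.

In particular, $\mathcal T_\sigma$ meets each component of $\mathcal T$ in a connected curve. The set $\mathcal S=\{\eta\sigma_0^{-k}\mid k\ge1\}$ meets each of these curves and has no isolated points.

*Step 2: Coleman series.* Fix a generator of the Tate module of the Lubin–Tate group, and let $\mathbf y_n\in\mathbf D_\sigma$ be the image of its $n$-th term under $\tilde\sigma$. Then $\kappa_{\mathbf y_n}(s)=\mathbf e(Tr(\beta s/\pi^n))$ for a fixed generator $\beta$ of $\mathfrak D^{-1}$.

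Let $\alpha$ be a norm-coherent sequence of units in the Lubin–Tate tower. Let $\ell_\alpha$ be the logarithm of the $\sigma$-conjugate of its Coleman series [12], and let $m_\alpha$ be the corresponding distribution. The function
$$I_\alpha(x)=x(\beta)^{-1}\int_{\mathcal O_K^*}x^{-1}\,dm_\alpha$$
is analytic on $\mathcal T_\sigma$. For $x=\eta\sigma_0^{-k}$ with $k\ge0$, and $n=n(\eta)$, the formula for $g(\eta)$ gives
$$\sum_{s\in(\mathcal O_K/\pi^n)^*}\eta(s)\,(\partial^k\ell_\alpha)([s]\mathbf y_n)=(\varpi/\sigma_0(\beta))^k\,g(\eta)\,I_\alpha(x).\tag{4}$$

By Kummer theory, $\alpha$ defines a section $[\alpha](x)$ of $H^1(x\varepsilon)$. These sections span the fibre at every $x\ne1$. Indeed, the second Iwasawa cohomology group of $\mathbf Z_p(1)$ is $\mathbf Z_p$ with trivial action, and so is the quotient of the first by the units.

Form the exterior product of the $\mathbf h_\tau(x)$ for $\tau\ne\sigma$, with $[\alpha](x)$ in the $\sigma$-th place. It equals $\lambda_\alpha(x)z(x\varepsilon)$ for a meromorphic function $\lambda_\alpha$ on $\mathcal T_\sigma$. At each point $\eta\sigma_0^{-k}$ with $k\geq 0$, all the $\lambda_\alpha$ are regular and at least one is non-zero.

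*Step 3: reciprocity.* When $k=0$, the left side of (4) is $\tilde\sigma(\log[\alpha](\eta))$. Thus, for a constant $A_0\ne0$,
$$\lambda_\alpha(\eta)\,r(\eta\varepsilon)=A_0\,g(\eta)\,I_\alpha(\eta).\tag{5}$$

When $k\ge1$ we use Kato's explicit reciprocity law ([18] Theorem II.2.1.7). It states that the class of $\alpha$, twisted by $\sigma_0^{-k}$ and taken at the $n$-th layer of the tower, has dual exponential
$$\pm\frac{\sigma(\pi)^{-nk}}{(k-1)!}\,(\partial^k\ell_\alpha)(\mathbf y_n).$$
The basis of $D_{dR}$ used here is a fixed vector tensored with the $k$-th power of another. The bases $\mathbf a_\tau$ and $\mathbf n_\tau$ are multiplicative as well. Therefore corestriction to $K$ and (4) give
$$\lambda_\alpha(x)\,r(x\varepsilon)=\pm A_1B^k\,\frac{\sigma(\pi)^{-nk}}{(k-1)!}\,g(\eta)\,I_\alpha(x)\qquad(x=\eta\sigma_0^{-k}\in\mathcal S),\tag{6}$$
with non-zero constants $A_1$ and $B$ independent of $\alpha$, $\eta$ and $k$.

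By (6), the identity $I_\alpha\lambda_{\alpha'}=I_{\alpha'}\lambda_\alpha$ holds on $\mathcal S$, and hence on $\mathcal T_\sigma$. So there is one meromorphic function $F_\sigma$ with $F_\sigma\lambda_\alpha=A_0I_\alpha$ for all $\alpha$. By (5) and (6) it is regular and non-zero at every $\eta\sigma_0^{-k}$ with $k\ge0$, and it takes the values stated in (i).

*Step 4: a difference equation.* Let $x=\eta\sigma_0^{-k}\in\mathcal S$ and $\delta=x\varepsilon\sigma^{-1}$. Then $x\sigma_0^{-1}\varepsilon=\delta\mu_{\sigma(\pi)}$, so Lemma 4.6 and (3) give
$$r(x\varepsilon)=-k\,c_\sigma(\delta)\,\sigma(\pi)^{-a(\eta,k+1)}\,r(x\sigma_0^{-1}\varepsilon).$$
On substituting in (6), the factor $k$ cancels against the factorials, and we obtain
$$\frac{F_\sigma(x)}{B\,c_\sigma(x\varepsilon\sigma^{-1})\,F_\sigma(x\sigma_0^{-1})}=\pm\,\sigma(\pi)^{-n(\eta)-a(\eta,k+1)}.$$
The left side is meromorphic on $\mathcal T_\sigma$, and on $\mathcal S$ it takes values in a discrete subset of $C^*$. Since $\mathcal S$ has no isolated points, it is constant on each component. This proves (ii). Taking $k=1$ and using the last part of Lemma 4.6 proves (iii).

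Finally, (ii) shows that the divisor of $F_\sigma$ is invariant under translation by $\sigma_0$. Every orbit of this translation is infinite and relatively compact. So the divisor is empty, and $F_\sigma$ is a unit. □

**Theorem 4.8**

*There is a unit $F$ on $\mathcal T$ with $F(\eta)=r(\eta\varepsilon)/g(\eta)$ for all $\eta$.*

**Proof**

Let $w$ be the number of roots of unity in $K$. Choose $Y_1\in\mathbf D_\sigma$ with $i_\sigma(Y_1)=\sigma_0^w$, and put $Y_j=[j]Y_1$ for $j\ge0$. These points are distinct, and $|Y_j|\le|Y_1|<1$.

By Proposition 4.7(ii), $F_\sigma(x\sigma_0^{wj})/F_\sigma(x)$ extends to a unit $H_j$ on $\mathcal T$, with $H_0=1$. Each $H_j$ is bounded, and therefore so is each divided difference
$$\Delta_j(x)=\sum_{i\le j}H_i(x)\prod_{l\le j,\ l\ne i}(Y_i-Y_l)^{-1}.$$
If $x$ has finite order, then $y\mapsto F_\sigma(x\,i_\sigma(y))/F_\sigma(x)$ is a unit on $\mathbf D_\sigma$ with value 1 at 0. It therefore lies in $\mathcal O_C[[y]]$, and so its divided differences $\Delta_j(x)$ are integral. By Lemma 4.1, $|\Delta_j|\le1$ on all of $\mathcal T$.

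Consequently the Newton series
$$\Phi_\sigma(x,y)=\sum_{j\ge0}\Delta_j(x)\prod_{i<j}(y-Y_i)$$
converges on $\mathcal T\times\mathbf D_\sigma$. It is bounded by 1 and $\Phi_\sigma(x,0)=1$, so it is a unit. For $x$ of finite order it equals $F_\sigma(x\,i_\sigma(y))/F_\sigma(x)$.

Write $\Sigma=\{1,\dots,d\}$ and $\mathbf D=\prod\mathbf D_\sigma$. Fix $x_0$ of finite order in a given component of $\mathcal T$. For $y\in\mathbf D$ put $x_j=x_0\,i_1(y_1)\cdots i_j(y_j)$ and
$$\tilde F(y)=F_1(x_0)\prod_{j=1}^d\Phi_j(x_{j-1},y_j).$$
This is a unit on $\mathbf D$. The $F_\sigma$ agree at non-trivial points of finite order. So if $y$ is torsion and $x_1,\dots,x_d\ne1$, the product telescopes to $F_1(x_d)$.

Consider the homomorphism $i=\prod i_\sigma:\mathbf D\to\mathcal T^0$. The weight $w_\sigma(i(y))$ is a non-zero constant times the Lubin–Tate logarithm of $y_\sigma$. Hence $i$ is a local isomorphism, and its kernel consists of torsion points.

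Let $y'\in\ker i$. The bounded function $\tilde F(y+y')-\tilde F(y)$ vanishes at all torsion points outside the zero set of
$$\prod_{j=1}^d(x_j(y)(s)-1)(x_j(y+y')(s)-1),$$
where $s\in\mathcal O_K^*$ has infinite order. This product is a non-zero bounded function. Applying Lemma 4.1 to the product of the two functions shows that $\tilde F$ is invariant under $\ker i$.

Choose an affinoid open subgroup $U\subset\mathbf D$ which $i$ maps isomorphically onto $U'\subset\mathcal T^0$. Then $i:[p^n]^{-1}U\to[p^n]^{-1}U'$ is a homomorphism between finite étale covers of $U$. It is therefore a finite Galois cover of an open and closed subgroup. For large $n$ this subgroup contains any given closed polydisc about 1. So $\tilde F(y)=F(x_0i(y))$ for a unit $F$ on $x_0\mathcal T^0$. Taking $y=(y_1,0,\dots,0)$ shows that $F$ extends $F_1$. □

We return to the notation of Definition 3.4 and Lemma 3.5.

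**Corollary 4.9**

*For each non-trivial irreducible representation $V$ of $G$ there is a series $F_V\in\mathcal O_C[[T]]^*$ such that $F_V(0)=f(V)$ and*
$$F_V(\chi)=Reg(V,\chi)/g(V\otimes\chi)$$
*for all but finitely many $\chi$ of finite order.*

**Proof**

Since $|f(V)|=1$, it suffices to find a unit on the disc with these values.

*Induced representations.* Let $K\subset L$, let $\xi$ be a character of $G(L/K)$, and let $V'=Ind\,\xi$. We claim that $Reg(V',\chi)/g(V'\otimes\chi)$, restricted to those $\chi$ for which $\xi\chi$ is ramified, extends to a unit on the disc.

Write $\xi\chi=\eta\mu_u$, where $\eta$ and $u$ depend analytically on $\chi$. By Shapiro's lemma, the bases of $P^*$ trivialise $\mathcal L$ along the family $\xi\chi\varepsilon$, and $\log$ becomes $(\chi(\tilde\tau)\,\tilde\tau\circ\log)_\tau$. This trivialisation differs from $z$ by a unit on the disc. The ratio $\mathbf a_\tau(\xi\chi)/\mathbf n_\tau(\xi\chi)=\mathbf a_\tau(\mu_u)/\mathbf n_\tau(\mu_u)$ is also a unit on the disc, because $\mu_u$ runs through a family of Galois characters of weight zero.

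Thus $Reg(V',\chi)$ is a unit times $r(\xi\chi\varepsilon)$. By (3), §3.3 and Theorem 4.8,
$$r(\xi\chi\varepsilon)/g(\xi\chi)=F(\eta)\,u^{a(\eta)+n(\eta)+v_K(\mathfrak D)}.$$
The exponent is constant by Proposition 4.7(iii). This proves the claim.

*Ramified $V$.* In the faithful quotient of $G$ acting on $V$, the inertia group is non-trivial, normal and soluble. So it contains a non-trivial abelian normal subgroup $Z$ of that quotient, and $V^Z=0$. By Clifford theory, $V$ is induced from a $\lambda$-isotypic representation of the stabiliser of some character $\lambda\ne1$ of $Z$.

Apply Brauer induction in this stabiliser and take $\lambda$-isotypic parts. The $\lambda$-part of a representation induced from a character of a subgroup $H$ is either zero or induced from a character of $HZ$ extending $\lambda$. Hence $V=\sum n_i\,Ind\,\xi_i$ with every $\xi_i$ ramified. The claim now gives $F_V$, including its value at $\chi=1$.

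*Unramified $V=\nu$.* The claim gives a unit $F_\nu$ with the required values at all $\chi\neq1$. It remains to compute $F_\nu(0)$. Put $u=\nu(p)$ and let $L_0$ be the field cut out by $\nu$.

Let $\alpha$ be a norm-coherent sequence of units in $L_0(\zeta_\infty)$. Its Coleman series satisfies $\alpha_n=(Fr^{-n}Col_\alpha)(\zeta_n-1)$. Put $\ell=\sum_{s\in G(L_0/\mathbf Q_p)}\nu(s)\,s(\log Col_\alpha)$. By [12],
$$\sum_{\zeta^p=1}\ell(\zeta(1+X)-1)=u\,\ell((1+X)^p-1),$$
and $\ell(X)-up^{-1}\ell((1+X)^p-1)$ is the transform of a bounded measure $m$ on $\mathbf Z_p^*$. For $\chi\ne1$ of conductor $p^n$ we obtain
$$\log[\alpha](\chi)=u^{-n}\sum_s\chi(s)\ell(\zeta_n^s-1)=g(\nu\chi)\int\chi^{-1}dm.$$
At $\chi=1$ we obtain $\log[\alpha](1)=(1-u^{-1})\ell(0)$, whereas $\int dm=(1-u/p)\ell(0)$.

Since $\nu\ne1$, the complex $P^*\otimes\nu[1/p]$ has cohomology only in degree 1, at every point of the disc. That cohomology is free of rank one and is generated by the classes $[\alpha]$. Hence $\lambda_\alpha(\chi)=\log[\alpha](\chi)/Reg(\nu,\chi)$ extends to a bounded analytic function, and we may choose $\alpha$ so that it is non-zero at $\chi=1$. By Lemma 4.1, $F_\nu\lambda_\alpha=\int\chi^{-1}dm$ identically. Evaluating at $\chi=1$ gives $F_\nu(0)=f(\nu)$. □

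## 5 The local terms for highly ramified twists

**5.1** *The $(\varphi,\Gamma)$-module of the group-ring*

Let $H=\Omega_{\mathbf Q_p(\zeta_\infty)}$, and let $\gamma_c$ be the automorphism $\zeta_n\mapsto\zeta_n^c$. Let $\mathbf A$ be Fontaine's ring, the completed maximal unramified extension of $\mathbf Z_p\{\{X\}\}$, where $\varphi(X)=(1+X)^p-1$ and $\gamma_c(X)=(1+X)^c-1$. We have $\mathbf A\subset\breve{\mathbf A}$, and the field of norms identifies $\mathcal H$ with $\Omega_{\mathbf Q_p^{ab}}$. In particular $\mathcal H$ maps into $[G,G]$.

Let $\Omega_{\mathbf Q_p}$ act on $\mathbf A[G]$ and on $C[G]$, both on the coefficients and by left multiplication. Put $D=\mathbf A[G]^H$. We use the following results of Cherbonnier and Colmez ([9], [10]; see also [1] Theorem II.6).

(a) $D$ has a $\mathbf Z_p\{\{X\}\}$-basis $(e_j)$ consisting of overconvergent elements.

(b) On an overconvergent element, $\iota_n=\theta\circ\varphi^{-n}$ is defined for large $n$. Its value lies in $C[G]$ and is fixed by $\Omega_{\mathbf Q_p(\zeta_n)}$. The map $\iota_n$ is Galois equivariant, and $\iota_n(X)=\zeta_n-1$.

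(c) There is an isomorphism $D^{\psi=1}\cong\varprojlim H^1(\mathbf Q_p(\zeta_n),\mathbf Z_p[G])$. Each $y\in D^{\psi=1}$ is overconvergent, and for large $n$ the dual exponential of its $n$-th component is $p^{-n}\iota_n(y)$.

Let $S=\Lambda\setminus p\Lambda$. For $y\in D^{\psi=1}$ and $\chi$ of large conductor $p^n$, put
$$y(\chi)=\sum_{c\in(\mathbf Z/p^n)^*}\chi(c)^{-1}\gamma_c(\iota_ny)\in C[G].$$

**Lemma 5.2**

*There exist $y\in D^{\psi=1}$ and $x\in GL(\Lambda_S[G])$ such that, for all irreducible $V$ and all $\chi$ of sufficiently large conductor $p^n$,*
$$Reg(V,\chi)^{-1}=Det(x)(V^\vee)(\chi)\cdot Det(p^{-n}y(\chi))(V^\vee).$$

**Proof**

Let $Q^*=Hom_\Lambda(P^*,\Lambda)[-2]$, with the contragredient action of $G$ and the dual bases. By local duality ([15] §1.6) it computes the Iwasawa cohomology of $\mathbf Z_p[G]$ over the $\mathbf Z_p$-extension. Its specialisation at $(V^\vee,\chi)$ computes $H^*(\mathbf Q_p,V^\vee\otimes\chi^{-1})$.

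The dual exponential is the transpose of $\log^{-1}$ ([18] Theorem II.1.4.1). Transposing Definition 3.4 therefore expresses $Reg(V,\chi)$ as the determinant of the specialised map $Q^2\oplus V^\vee\oplus Q^0\to Q^1$ whose components are a section of the differential, a lift of $(\exp^*)^{-1}$, and the differential. Sign conventions contribute at most a factor $(-1)^{\dim V}$, which may be absorbed into $x$.

The module $H^2(Q^*)$ is finitely generated over $\mathbf Z_p$, so $Q^1_S\to Q_S^2$ is onto. The map $Q^0_S\to Q^1_S$ is injective modulo $p$, and $\mathbf F_p((T))[G]$ is self-injective, so this map is split injective. Since $\Lambda_S[G]$ is semilocal, $H^1(Q^*)_S$ is free of rank one.

The second Iwasawa cohomology group over $\mathbf Q_p(\zeta_\infty)$ is also $S$-torsion. Top cohomology commutes with base change, so corestriction maps $(D^{\psi=1})_S$ onto $H^1(Q^*)_S$. Choose $y\in D^{\psi=1}$ mapping to a basis.

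A section of the differential, a cocycle representing $y$, and the differential together give an isomorphism $Q_S^2\oplus\Lambda_S[G]\oplus Q_S^0\to Q_S^1$. Call its matrix $x^{-1}$. It can be specialised at all but finitely many $\chi$. By §5.1(c), the dual exponential of the specialisation of $y$ is $p^{-n}y(\chi)$. Comparing the two determinants gives the formula. □

Put $q_N=\varphi^N(X)$. For a $p$-adically complete ring $R$ let
$$\mathcal B_{N,k}(R)=\Big\{q_N^{-k}\sum_{i\ge0}f_i\cdot(p/q_N^k)^i\ \Big|\ f_i\in R[[X]]\Big\}\subset R\{\{X\}\}.$$
The union of the $\mathcal B_{0,k}(\mathbf Z_p)$ is the ring of overconvergent series. We have $\varphi^N\mathcal B_{0,k}\subset\mathcal B_{N,k}$ and $\mathcal B_{N,k}\mathcal B_{N,k}\subset\mathcal B_{N,2k}$. Elements of $\mathcal B_{N,k}(\mathcal O_C)$ can be evaluated at $\zeta_n^a-1$ as soon as $k\,v(\zeta_{n-N}-1)<1$.

**Lemma 5.3**

*There are elements $b_N\in D$, for $N\geq2$, and integers $k,n_0$ independent of $N$, with the following properties for every irreducible $V$.*

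(i) *$Det(b_N)(V)\in\mathcal B_{N,k}(\mathcal O)$.*

(ii) *If $N+n_0\le n<2N$, if $|G|$ divides $n$, and if $\chi=\chi_{a,n}$, then*
$$Det(y(\chi))(V)=g(\chi^{-1})^{\dim V}\,{\det}_V(a)\cdot Det(b_N)(V)(\zeta_n^a-1).$$

**Proof**

Write $y=\sum_{0\le i<p^N}(1+X)^i\varphi^N(y_i)$, where $y_i=\psi^N((1+X)^{-i}y)$. Define
$$b_N=\sum_{0<i<p^N,\ p\nmid i}(1+X)^{\log i}\,\varphi^N(\gamma_i^{-1}y_i).$$

We first bound the $y_i$ uniformly in $N$. Since $X^p\equiv q_1$ modulo $p\mathbf Z_p[X]$, a geometric series shows that $\mathcal B_{0,pk}\subset\mathcal B_{1,k}$. Hence $\psi(\mathcal B_{0,pk})\subset\mathcal B_{0,k}$.

Put $\mathcal N_k=\oplus_j\mathcal B_{0,k}(\mathbf Z_p)e_j$. Take $k$ so large that $y\in\mathcal N_k$ and that the matrix expressing the $e_j$ in terms of the $\varphi(e_j)$ has entries in $\mathcal B_{0,k}$. As $2k\le pk$, it follows that $\psi(\mathcal N_k)\subset\mathcal N_k$. So every $y_i$ lies in $\mathcal N_k$.

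The Galois group acts isometrically on the rings of overconvergent elements. After increasing $k$, the matrices of all the $\gamma_c$ therefore have entries in $\mathcal B_{0,k}$. Thus
$$b_N\in\sum_j\mathcal B_{N,2k}(\mathbf Z_p)\,\varphi^N(e_j).$$

The coefficients of the polynomial $Det(\sum t_je_j)(V)$ in the variables $t_j$ are overconvergent, and $H$ acts on them through $\det_V^{-1}$. By the local Kronecker–Weber theorem this character of $H$ is unramified, of order dividing $|G|$. So these coefficients are overconvergent Laurent series in $X$, whose own coefficients are fixed by $\varphi^{|G|}$. This proves (i), after a further increase of $k$.

For (ii), choose $n_0$ so that $\iota_n$ is defined on all the fixed elements above for $n\ge n_0$. Then $\iota_n(y)=\sum_i\zeta_n^iw_i$, where $w_i=\iota_{n-N}(y_i)$. The element $\gamma_cw_i$ depends only on $c$ modulo $p^{n-N}$, and $n-N<N$. We have
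$$y(\chi)=\sum_i\sum_c\chi(c)^{-1}\zeta_n^{ic}\,\gamma_cw_i.$$
Now $\log(1+p^Nt)\equiv p^Nt$ modulo $p^n$. So replacing $c$ by $c(1+p^Nt)$ multiplies the summand by $\zeta_n^{p^Nt(ic-a)}$. Summing over $t$ leaves only the terms with $ic\equiv a$ modulo $p^{n-N}$.

We may therefore omit the $i$ divisible by $p$, and for the others replace $\gamma_cw_i$ by $\gamma_{a/i}w_i$ throughout. Since $\chi(i)=\zeta_n^{a\log i}$, this gives
$$y(\chi)=g(\chi^{-1})\sum_{p\nmid i}\chi(i)\,\gamma_{a/i}w_i=g(\chi^{-1})\,\gamma_a(\iota_nb_N).$$

Lift $\gamma_a$ to the inertia group of $\mathbf Q_p$ and take determinants. Left multiplication by the lift contributes $\det_V(a)$. On the Laurent series above, $\iota_n$ followed by the lift is evaluation at $\zeta_n^a-1$, because $|G|$ divides $n$. □

**Proposition 5.4**

*Suppose that $L$ contains the unramified extension of $\mathbf Q_p$ of degree $p$. Then for every $m\geq1$ there is a determinantal function which is congruent to $f$ modulo $p^m$ on all non-trivial irreducible representations of $G$.*

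**Proof**

Substitute $T=(1+X)^{\mathbf p}-1$. Then $X=\zeta_n^a-1$ corresponds to $\chi_{a,n}$, and $x$ becomes an element of $GL(W\{\{X\}\}[G])$. For non-trivial irreducible $V$ put
$$\Psi_V={\det}_V(-1)\,Det(x)(V^\vee)\,Det(b_N)(V^\vee),\qquad Z_V=F_V\Psi_V-1.$$

Let $N$ be large. Let $\Pi$ be the product of the $p^n$-th cyclotomic polynomials in $1+X$, over all $n$ divisible by $|G|$ with $3N/2\le n<2N$. It has at least $m$ such factors. We have $g(\chi)g(\chi^{-1})=p^n$ for $\chi=\chi_{a,n}$. Hence (1), Corollary 4.9 and Lemmas 5.2 and 5.3 show that $Z_V$ vanishes at every root of $\Pi$.

Choose $s\in S$ clearing the denominators of all the $Det(x)(V^\vee)$. Then $sZ_V\in\mathcal B_{N,k}(\mathcal O_C)$, with $s$ and $k$ independent of $N$. Put $m'=m+2N$. Truncating the defining series gives
$$q_N^{k(m'+1)}sZ_V=Z'+p^{m'}Z'',$$
where $Z'\in\mathcal O_C[[X]]$, and $Z''\in\mathcal O_C\{\{X\}\}$ takes integral values at the roots of $\Pi$. So the values of $Z'$ at these roots are divisible by $p^{m'}$.

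Since $\Pi$ divides $(1+X)^{p^{2N}}-1$, its derivative at each root divides $p^{2N}$. By Lagrange interpolation, the remainder of $Z'$ on division by $\Pi$ is divisible by $p^m$. Thus
$$sZ_V\in q_N^{-k(m'+1)}\,\Pi\cdot\mathcal O_C[[X]]\quad\text{modulo }p^m.$$

Modulo $p^m$, the series $q_N^{-j}$ has a pole of order at most $(j+m)p^N$, and $s^{-1}$ has a pole of order independent of $N$. Each factor of $\Pi$ is congruent modulo $p$ to a power of $X$ with exponent at least $p^{3N/2-1}$. As there are at least $m$ factors, $\Pi$ vanishes to at least that order modulo $p^m$. But
$$p^{3N/2-1}-\big(k(m+2N+1)+m\big)p^N\longrightarrow\infty\quad\text{as }N\to\infty.$$
So we can fix $N$ such that $Z_V\in X\mathcal O_C[[X]]$ modulo $p^m$ for every non-trivial irreducible $V$.

Then $\Psi_V$ is congruent modulo $p^m$ to a power series with constant term $F_V(0)^{-1}$. It is therefore a unit, and by §2.3
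$$lc(\Psi_V)\equiv f(V)^{-1}\pmod{p^m}.$$

By hypothesis $G$ has a character of order $p$. So every simple $\overline{\mathbf F}_p[G]$-module, including the trivial one, occurs in the reduction of a non-trivial irreducible representation. Hence $b_N$ acts invertibly on all of them, and is a unit of $\breve{\mathbf A}[G]$. Proposition 2.4 now applies to both $x$ and $b_N$. Also $\det_V(-1)$ is the determinant of a fixed element of $G$. Therefore $V\mapsto lc(\Psi_V)^{-1}$ is the restriction of a determinantal function. □

## 6 Conjecture 3.2 for all Galois extensions

**6.1** Proposition 5.4 says nothing about the trivial representation. We recover the missing congruence from the unramified case of the conjecture.

**Theorem 6.2**

(i) *For every prime $p$ and every Galois extension $L/K$ of finite extensions of $\mathbf Q_p$, the invariant $R_{L/K}$ vanishes.*

(ii) *For every Galois extension $L/K$ of number fields,*
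$$T\Omega^{loc}(L/K,1)=0\in K_0(\mathbf Z[G(L/K)],\mathbf Q).$$

**Proof**

By §3.1(a), part (ii) follows from part (i). For part (i), §3.1(b) allows us to pass to the Galois closure over $\mathbf Q_p$. So we may assume that $K=\mathbf Q_p$.

Let $m$ be the integer attached to $G=G(L/\mathbf Q_p)$ by Lemma 2.2. Let $L_0/\mathbf Q_p$ be unramified of degree $p^m$, and let $f$ be the function of Lemma 3.5 for $LL_0/\mathbf Q_p$. By §3.1(b), its restrictions to the representations of $G$ and of $G(L_0/\mathbf Q_p)$ describe $-R_{L/\mathbf Q_p}$ and $-R_{L_0/\mathbf Q_p}$ in the same way.

By Proposition 5.4 there is a determinantal function $f_0$ such that $h=f/f_0$ is congruent to 1 modulo $p^m$ on all non-trivial irreducible representations of $G(LL_0/\mathbf Q_p)$.

By §3.1(c), $R_{L_0/\mathbf Q_p}=0$. So, on the characters $\nu$ of $G(L_0/\mathbf Q_p)$, the function $h$ is given by an element of $\mathcal O_C[G(L_0/\mathbf Q_p)]$. Orthogonality of characters gives
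$$0\equiv\sum_\nu h(\nu)\equiv h(1)+(p^m-1)\pmod{p^m}.$$
Hence $h(1)\equiv1$ as well. Thus $f\equiv f_0$ modulo $p^m$ on every irreducible representation of $G$, and Lemma 2.2 gives $R_{L/\mathbf Q_p}=0$. □

**Corollary 6.3**

*Let $L/K$ be any Galois extension of number fields, with group $G$.*

(i) *Chinburg's invariant $\Omega(L/K,2)$ equals the Cassou-Noguès–Fröhlich root number class $W_{L/K}$ in $\mathcal{CL}(\mathbf Z[G])$.*

(ii) *The conjectures of [7] for the leading terms of the equivariant zeta function of $L/K$ at $s=0$ and at $s=1$ are equivalent.*

**Proof**

The vanishing of $T\Omega^{loc}(L/K,1)$ implies (i) by [3] Remark 4.2(iv), and it implies (ii) by [7] Theorem 5.2. □
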